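\documentclass[11pt]{amsart}
\usepackage[letterpaper,hmargin=1.3in,top=1.3in,bottom=1.2in]{geometry}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\renewcommand{\O}{\mathbb{O}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Int}{\textnormal{Int}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
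\newcommand{\pr}{\mathrm{pr}}

\title[Noetherianity of polynomial Krull domains]{Noetherianity of polynomial Krull domains in several variables is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that no algorithm recognizes the Noetherian rings among the Krull domains between $\Z[X_1,\ldots,X_n]$ and $\Q[X_1,\ldots,X_n]$ when $n\geq 26$. In one variable all such domains are Noetherian, and Chang and Peruginelli described them by unions of $p$-adic balls. We show that undecidability already holds for rings of integer-valued polynomials on finite unions of polydiscs of $\C_p^n$ with rational radii and only two centers. The main tool is a dynamical criterion. To a concave piecewise affine map $\lambda$ we attach a union of polydiscs, whose ring is finitely generated if the recurrence $s_{t-1}+s_{t+1}=\lambda(s_t)$ has no bounded nonnegative solution, and is not Noetherian if it has such a solution but no periodic one. The argument is valid over every excellent DVR. It follows that over any field, finite fields included, one cannot decide whether the intersection of a normal monomial algebra with a translate of it is finitely generated.
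\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

Every integrally closed Noetherian domain is an intersection of discrete valuation rings (DVRs), and a basic problem of multiplicative ideal theory is to tell from the valuations whether such an intersection is Noetherian. For rings between $\Z[X]$ and $\Q[X]$ this problem was solved by Chang and Peruginelli \cite{CP}. There, every Krull domain is Noetherian by a theorem of Heinzer \cite{Heinzer}, and the Krull domains containing $\Z_{(p)}$ are the rings of integer-valued polynomials on suitable finite unions of balls of $\C_p$.

In this paper we study the same rings in several variables, with polydiscs in place of balls. A finite union of polydiscs still gives a Krull domain, and one would like a criterion, in terms of the centers and the radii, for this domain to be Noetherian. We prove that no effective criterion exists (Theorem \ref{thmA}), by showing that the answer is governed by a dynamical system which can simulate a Turing machine (Theorem \ref{thmB}).

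\subsection*{Main results}

Let $p$ be a prime, let $\C_p$ be the completed algebraic closure of $\Q_p$, with valuation $v$ and valuation ring $\O_p$. For $\alpha\in\Z^n$ and $\delta\in\Q^n$, the polydisc with center $\alpha$ and radii $\delta$ is
$$\bar B(\alpha,\delta)=\{z\in\C_p^n\mid v(z_i-\alpha_i)\geq\delta_i\text{ for }i=1,\ldots,n\}.$$
For $E\subseteq\C_p^n$ we put $\Int_\Q(E,\O_p)=\{f\in\Q[X_1,\ldots,X_n]\mid f(E)\subseteq\O_p\}$. If $E\subseteq\O_p^n$ is a finite union of polydiscs, this is a Krull domain between $\Z[X_1,\ldots,X_n]$ and $\Q[X_1,\ldots,X_n]$. A Turing machine is \emph{mortal} if it halts from every state and every two-sided infinite tape. Mortality is undecidable, by a theorem of Hooper \cite{Hooper}.

\begin{ThmIntro}\label{thmA}
Fix a prime $p$ and an integer $n\geq26$. There is no algorithm which, given finitely many pairs $(\alpha_j,\delta_j)\in\Z^n\times\Q_{\geq0}^n$, decides whether the Krull domain
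$$R=\Int_\Q\Big(\bigcup_j\bar B(\alpha_j,\delta_j),\O_p\Big)$$
is Noetherian. More precisely, from a Turing machine $M$ one can compute such pairs, with only two distinct centers $\alpha_j$, so that
\begin{enumerate}
\item[\upshape(a)] if $M$ is mortal, then $R$ is a finitely generated $\Z_{(p)}$-algebra;
\item[\upshape(b)] if $M$ is not mortal, then $R$ is not Noetherian.
\end{enumerate}
\end{ThmIntro}

\noindent See Theorem \ref{main}. The number of centers is optimal, since polydiscs with a common center always give a finitely generated ring (\S\ref{subsec:polydiscs}). We have not tried to minimize the number $26$.

To state the criterion behind Theorem \ref{thmA}, consider a map $\lambda\colon\R^m\to\R^m$ with components
\begin{equation}\label{lambda}
\lambda_i(b)=\min_{j}\,(\rho_{ij}\cdot b-d_{ij}),\qquad \rho_{ij}\in\Q_{\geq4}^m,\quad d_{ij}\in\Q\cap(0,1],
\end{equation}
where $j$ runs over a finite nonempty set. An \emph{orbit} of $\lambda$ is a sequence $(s_t)_{t\in\Z}$ in $\R^m$ with $s_{t-1}+s_{t+1}=\lambda(s_t)$ for all $t$. Let $X$ and $Y$ be two $m$-tuples of variables, and put
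$$Z_0=X,\qquad Z_1=Y,\qquad Z_2=\one-X,\qquad Z_3=\one-Y,$$
with indices modulo $4$ and $\one=(1,\ldots,1)$. Let $E(\lambda)\subset\C_p^{2m}$ be the union, over all $t,i,j$, of the polydiscs
\begin{equation}\label{tubes}
B_{t,i,j}=\{z\mid v(Z_t(z))\geq\rho_{ij}/d_{ij},\ \ v(Z_{t+1}(z))\geq-e_i/d_{ij}\}.
\end{equation}
Here $e_i$ is the $i$th unit vector, and valuations and inequalities are taken componentwise.

\begin{ThmIntro}\label{thmB}
Let $R=\Int_\Q(E(\lambda),\O_p)$.
\begin{enumerate}
\item[\upshape(a)] If $\lambda$ has no bounded orbit in $\R^m_{\geq0}$, then $R$ is a finitely generated $\Z_{(p)}$-algebra.
\item[\upshape(b)] If $\lambda$ has a bounded orbit in $\R^m_{\geq0}$ but no periodic one, then $R$ is not Noetherian.
\end{enumerate}
\end{ThmIntro}

\noindent See Theorems \ref{fg} and \ref{nonnoeth}. They are proved over an arbitrary excellent DVR, and the DVR $k[\tau]_{(\tau)}$ yields the following consequence.

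\begin{ThmIntro}\label{thmC}
Let $k$ be any field.
\begin{enumerate}
\item[\upshape(a)] Let $\sigma$ be the $k[\tau^{\pm1}]$-automorphism $X_i\mapsto1-X_i$ of $k[\tau^{\pm1}][X_1,\ldots,X_{26}]$. There is no algorithm which, given finitely many monomials generating a normal subalgebra $A$, decides whether $A\cap\sigma(A)$ is finitely generated.
\item[\upshape(b)] There is no algorithm which, given an action of the additive group $\Ga$ on a normal affine $k$-variety of dimension $28$, defined over the prime field, decides whether the ring of invariants is finitely generated.
\end{enumerate}
Both statements also hold with ``Noetherian'' in place of ``finitely generated''.
\end{ThmIntro}

\noindent See Corollaries \ref{global} and \ref{Ga}.

\medskip\noindent\textbf{Example.} Let $m=2$ and $\lambda(b)=(8b_1+4b_2-\frac12,\ 6b_1+6b_2-1)$. Then $E(\lambda)$ is a union of eight polydiscs of $\C_p^4$. Along an orbit, the difference $x_t$ of the two coordinates of $s_t$ satisfies $x_{t-1}+x_{t+1}=2x_t+\frac12$, so it is unbounded. Hence $R$ is finitely generated. A non-Noetherian ring in eight variables is given in Example \ref{ex8}.

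\subsection*{Context and previous work}\

\emph{Polynomial Krull domains.} The Dedekind and Krull domains between $\Z[X]$ and $\Q[X]$, and their class groups, are studied in \cite{Chang,Per,CP,AP}. In \cite{CP}, the residually transcendental DVRs of $\Q(X)$ over $\Z_{(p)}$ are parametrized by balls with rational radii. The valuations used below are their most direct analogues in several variables, and each is specified by finitely many rational numbers. Thus Theorem \ref{thmA} does not come from hiding a computation in a transcendental center or in an infinite set of primes.

\emph{Finite generation.} Non-Noetherian intersections of an affine domain with finitely many DVRs have been known since the work of Rees \cite{Rees} and Nagata \cite{Nagata} on Hilbert's fourteenth problem; see \cite{Totaro} for examples over finite fields. Mondal \cite{Mondal} showed that two finitely generated normal subalgebras of $\C[x,y,z]$ may have an intersection which is not finitely generated. On the algorithmic side, van den Essen \cite{vdE} and Derksen and Kemper \cite{DK} gave procedures for rings of unipotent invariants which stop exactly when the ring is finitely generated. The second problem listed in the introduction of \cite{DK} asks for an algorithm deciding finite generation. Theorem \ref{thmC}(b) answers it negatively in each characteristic. We know of no earlier published undecidability result for these questions.

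\emph{Methods.} The encoding of Turing machines by piecewise affine maps is due to Moore \cite{Moore}, and it was combined with Hooper's theorem in \cite{BBKPT}. The linear recurrence $s_{t-1}+s_{t+1}=c_ts_t$ is familiar from the cycles of curves resolving cusp singularities \cite{Hirzebruch}. Constructing functions on the universal cover of a cycle and symmetrizing them goes back to Tate and Mumford \cite{Mumford}; compare the theta functions of \cite{GHK}. That an infinite gluing process can obstruct finite generation, even over a finite field, is seen in an example of Koll\'ar presented in \cite[\S5]{Keel}. The new ingredients here are the polydiscs \eqref{tubes}, which make the recurrence vector valued and nonlinear, and the two implications of Theorem \ref{thmB}.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} recalls the facts we need about polydiscs and Weierstrass domains. Section \ref{sec:dyn} is elementary and concerns the orbits of $\lambda$. In Section \ref{sec:ring} we relate these orbits to the ring $R$ in both directions: minimal exponents of elements of $R$ lie on nonnegative orbits (Proposition \ref{propagation}), and unbounded orbits produce elements of $R$ (Proposition \ref{separation}). Theorem \ref{thmB} is deduced in Section \ref{sec:criterion}. In Section \ref{sec:machines} we construct $\lambda$ from a Turing machine and prove Theorems \ref{thmA} and \ref{thmC}.

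\addtocontents{toc}{\protect\setcounter{tocdepth}{2}}
\section{Preliminaries}\label{sec:prelim}

From now on, $V$ is an excellent DVR with uniformizer $p$ and quotient field $K$. We denote by $\KK$ the completion of an algebraic closure of the completion of $K$, by $v$ its valuation, with $v(p)=1$, and by $\O$ its valuation ring. For $V=\Z_{(p)}$ we have $\KK=\C_p$. Vectors are compared componentwise, $|b|=\sum_i|b_i|$, and $0\in\N$. In this section $X=(X_1,\ldots,X_n)$.

\subsection{Polydiscs}\label{subsec:polydiscs}

A function is \emph{integral} on $E\subseteq\KK^n$ if it maps $E$ into $\O$, and $\Int_K(E,\O)$ is the ring of polynomials of $K[X]$ which are integral on $E$. For $\alpha\in V^n$ and $\delta\in\R^n$, the monomial valuation $v_{\alpha,\delta}$ is defined by
$$v_{\alpha,\delta}\Big(\sum_s\gamma_s(X-\alpha)^s\Big)=\min_s\,(v(\gamma_s)+\delta\cdot s).$$
If $\delta\in\Q^n$, then $v_{\alpha,\delta}$ is discrete. It is also the minimum of $v(f(z))$ on the polydisc $\bar B(\alpha,\delta)\subset\KK^n$, because $\KK$ has value group $\Q$ and infinite residue field.

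Hence, if $E$ is a finite union of such polydiscs, $\Int_K(E,\O)$ is the intersection of $K[X]$ with finitely many DVRs, and so it is a Krull domain. If all the polydiscs have center $\alpha$, this ring is spanned over $V$ by the monomials $p^k(X-\alpha)^s$ with $(k,s)$ in a rational polyhedral cone. It is then finitely generated by Gordan's lemma.

\subsection{Weierstrass domains}\label{subsec:weierstrass}

Let $G\subset K[X]$ be a finite set which contains $p^rX_1,\ldots,p^rX_n$ for some $r$. The set
$$W(G)=\{z\in\KK^n\mid v(g(z))\geq0\text{ for all }g\in G\}$$
is a \emph{Weierstrass domain}. It is open in $\KK^n$. We write $\cO(W)$ for the affinoid algebra of $W=W(G)$; it is obtained by inverting $p$ in the $p$-adic completion of $V[G]$. We use the following standard facts \cite[\S\S5.1.4, 6.2.3, 6.2.4, 7.2.3, 8.2.1]{BGR}.
\begin{enumerate}
\item[(W1)] The algebra $\cO(W)$ is complete for the supremum norm, $K[X]$ is dense in it, and its power-bounded elements are those which are integral on $W$. For the unit polydisc, the supremum norm is the Gauss norm.
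\item[(W2)] (Tate) If $W$ is a finite union of Weierstrass domains $W_t$, then elements of the $\cO(W_t)$ which agree on the overlaps come from an element of $\cO(W)$.
\end{enumerate}

\begin{Lem}\label{weierstrass fg}
The $V$-algebra $\Int_K(W(G),\O)$ is finitely generated.
\end{Lem}
\begin{proof}
Let $A$ be the integral closure of $V[G]$ in $K[X]$. It is finitely generated because $V$ is excellent, and $A\subseteq\Int_K(W(G),\O)$. Moreover, $A$ is the intersection of $K[X]$ with the DVRs $A_P$, where $P$ runs over the height-one primes containing $p$. The valuation $w$ of $A_P$ is nonnegative on $V[G]$, so it extends by continuity to $\cO(W(G))$. If $f\in K[X]$ is integral on $W(G)$, then $f$ is power-bounded, so $w(f)\geq0$. Thus $A=\Int_K(W(G),\O)$.
\end{proof}

\section{Orbits of expanding systems}\label{sec:dyn}

In this section we collect the properties of the recurrence which are used later. No algebra is involved.

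\subsection{Orbits and chains}

\begin{Def}
An \emph{expanding system} of size $m$ is a map $\lambda$ given as in \eqref{lambda}. We denote by $\kappa$ the largest entry of the vectors $\rho_{ij}$. For $N\in\R$ we set
$$\lambda^N_i(b)=\min_j\,(\rho_{ij}\cdot b-Nd_{ij}),\qquad H_N(a,b)=(b,\lambda^N(b)-a).$$
A \emph{chain of level $N$} is a sequence $(s_t)_{t\in\Z}$ in $\R^m_{\geq0}$ such that $s_{t-1}+s_{t+1}\leq\lambda^N(s_t)$ for all $t$.
\end{Def}

The map $\lambda^N$ is nonincreasing in $N$, and $\lambda^N(Nb)=N\lambda(b)$ for $N>0$. We have
\begin{equation}\label{expansion}
\lambda^N(b+\delta)\geq\lambda^N(b)+4|\delta|\one\qquad(\delta\geq0),
\end{equation}
and, for $b\geq0$,
\begin{equation}\label{lower}
\lambda^N(b)\geq3|b|\one\qquad\text{if }N\leq0,\text{ or if }N=1\text{ and }|b|\geq1.
\end{equation}
The map $H=H_1$ is a homeomorphism of $\R^{2m}$, and it sends $(s_{t-1},s_t)$ to $(s_t,s_{t+1})$ along an orbit. The reverse of an orbit is an orbit. The \emph{forward orbit} of $x=(s_0,s_1)$ is $(s_t)_{t\geq0}$.

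Consider the convex cone
$$\cK=\{(\delta,\delta')\in\R^m_{\geq0}\times\R^m_{\geq0}\mid|\delta|\leq2|\delta'|\},$$
and write $x\preceq x'$ if $x'-x\in\cK$.

\begin{Lem}\label{cone}
If $x'-x=(\delta,\delta')\in\cK$, then $H_N(x')-H_N(x)=(\delta',\delta'')\in\cK$ and $|\delta''|\geq2|\delta'|$.
\end{Lem}
\begin{proof}
By \eqref{expansion}, $\delta''\geq4|\delta'|\one-\delta\geq2|\delta'|\one$.
\end{proof}

For $1\leq T\leq\infty$, let $\Omega_T$ be the set of pairs $(s_0,s_1)$ whose forward orbit satisfies $s_t\geq0$ for all $t\leq T$. We put $\Omega=\Omega_\infty$ and
$$C=\{(a,b,c)\mid(b,a)\in\Omega,\ (b,c)\in\Omega,\ a+c\leq\lambda(b)\}.$$
By Lemma \ref{cone}, if $x\in\Omega$, $x\preceq x'$ and $x'\neq x$, then $x'\in\Omega$ and the forward orbit of $x'$ is unbounded.

\begin{Lem}\label{chains}
For finite $T$, the set $\Omega_T$ is a rational polyhedron. For $N>0$, the set $NC$ consists of the triples of consecutive terms of chains of level $N$. In particular, $N'C\subseteq NC$ if $N'\geq N>0$.
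\end{Lem}
\begin{proof}
Let $s_0,s_1,\ldots\geq0$ satisfy $s_{t-1}+s_{t+1}\leq\lambda(s_t)$ for $1\leq t<T$. Then $(s_t,s_{t+1})\preceq H(s_{t-1},s_t)$, so $(s_t,s_{t+1})\preceq H^t(s_0,s_1)$ by Lemma \ref{cone} and induction. Hence $\Omega_T$ is the set of initial pairs of such sequences. For finite $T$, this is a projection of a rational polyhedron. For $T=\infty$, applying this in both directions and scaling by $N$ gives the second claim.
\end{proof}

\subsection{Escaping pairs}

A pair $(a,b)$ of nonnegative vectors is \emph{escaping} if $|b|\geq\max(1,|a|)$.

\begin{Lem}\label{escape}
\begin{enumerate}
\item[\upshape(1)] If $(a,b)$ is escaping, then so is $H(a,b)=(b,c)$, and $|c|\geq2|b|$. In particular, $(a,b)\in\Omega$.
\item[\upshape(2)] If $(a,b)$ is escaping, then any three consecutive terms of $a,\ b,\ b+\one,\ b+2\cdot\one,\ldots$ satisfy the inequality defining chains of level $1$.
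\item[\upshape(3)] An unbounded nonnegative forward orbit satisfies $|s_{t+1}|>\max(1,|s_t|)$ for some $t$.
\end{enumerate}
\end{Lem}
\begin{proof}
Items (1) and (2) follow from \eqref{lower}. For (3), choose $t$ such that $|s_{t+1}|$ exceeds $1,|s_0|,\ldots,|s_t|$.
\end{proof}

\begin{Lem}\label{polytope}
Suppose that $\lambda$ has no bounded nonnegative orbit. Then the forward orbit of each $x\in\Omega$ is unbounded, and $\{(a,b,c)\in C\mid|b|\leq m\kappa\}$ is a rational polytope.
\end{Lem}
\begin{proof}
If the forward orbit of $x\in\Omega$ were bounded, a limit point of $H^t(x)$, $t\to\infty$, would lie on a bounded nonnegative orbit. This proves the first claim.

For the second claim, it suffices by Lemma \ref{chains} to show that, for each compact set $Q$, we have $Q\cap\Omega=Q\cap\Omega_T$ for large $T$. Otherwise, choose $x_T\in(Q\cap\Omega_T)\setminus\Omega$ for every $T$, and let $x\in\Omega$ be a limit point of the $x_T$. The forward orbit of $x$ satisfies the strict inequality of Lemma \ref{escape}(3) for some $t$. So does the forward orbit of $x_T$ for some $T>t$. Then $H^t(x_T)$ is escaping and $x_T\in\Omega$, a contradiction.
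\end{proof}

\subsection{Bounded orbits}

The next lemma provides the valuation which will detect the failure of Noetherianity.

\begin{Lem}\label{support}
Let $(s^*_t)$ be a bounded nonnegative orbit. There exists $\xi\in\R^{2m}_{>0}$ such that $\xi\cdot(s_0^*,s_1^*)=1$ and $\xi\cdot(s_0,s_1)\geq1$ for every nonnegative orbit $(s_t)$. The inequality is strict if $(s_t)_{t\geq0}$ is unbounded.
\end{Lem}
\begin{proof}
Let $A_t$ be a matrix whose $i$th row is a vector $\rho_{ij}$ attaining the minimum in $\lambda_i(s_t^*)$. Then $\lambda(b)-\lambda(s_t^*)\leq A_t(b-s_t^*)$ for all $b$.

We claim that there are row vectors $\pi_t$, $t\geq0$, with $|\pi_1|=1$ and
$$\pi_{t-1}+\pi_{t+1}=\pi_tA_t\quad(t\geq1),\qquad 3|\pi_{t+1}|\one\leq\pi_t\leq\kappa|\pi_{t+1}|\one\quad(t\geq0).$$
Indeed, start from $\pi_{T+1}=0$, $\pi_T=\one$ and solve the recurrence downwards. The inequalities hold for $t<T$ by descending induction. Normalize so that $|\pi_1|=1$, and pass to a diagonal subsequence as $T\to\infty$. Note that $\pi_t\to0$ as $t\to\infty$.

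Let $(s_t)$ be a nonnegative orbit. Put $\delta_t=s_t-s_t^*$ and $w_t=\pi_t\delta_{t+1}-\pi_{t+1}\delta_t$. For $t\geq1$,
$$w_t-w_{t-1}=\pi_t(\delta_{t-1}+\delta_{t+1})-\pi_tA_t\delta_t\leq0.$$
If $(s_t)_{t\geq0}$ is bounded, then $w_t\to0$, so $w_0\geq0$. If it is unbounded, then by Lemma \ref{escape} we have $|s_t|\leq|s_{t+1}|$ for large $t$, and $|s_t|\to\infty$. Hence, for large $t$,
$$w_0\geq w_t\geq|\pi_{t+1}|\,\big(3|s_{t+1}|-\kappa|s^*_{t+1}|-|s_t|\big)>0.$$
Thus $\pi_0\delta_1-\pi_1\delta_0\geq0$, with strict inequality in the unbounded case.

The reversed orbits give vectors $\pi_0',\pi_1'$, depending only on $(s_t^*)$, with $\pi_0'\delta_0-\pi_1'\delta_1\geq0$. Add the two inequalities. The vector $\xi=(\pi_0'-\pi_1,\pi_0-\pi_1')$ has all its entries at least $2$. Finally $s_0^*\neq0$, because $\lambda(0)$ is negative, so we can rescale $\xi$ to get $\xi\cdot(s_0^*,s_1^*)=1$.
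\end{proof}

\section{The Krull domain of an expanding system}\label{sec:ring}

Throughout this section and the next, $\lambda$ is an expanding system of size $m$. We define $Z_t$, $B_{t,i,j}\subset\KK^{2m}$ and $E(\lambda)$ as in \eqref{tubes}, and we set
$$R=R(\lambda)=\Int_K(E(\lambda),\O)\subset K[X,Y].$$
In \S\ref{subsec:exponents} we find restrictions on the elements of $R$, and in \S\ref{subsec:construct} we construct elements of $R$.

Since $Z_{t-1}+Z_{t+1}=\one$, we may replace $Z_{t+1}$ with $Z_{t-1}$ in \eqref{tubes}. Hence $B_{t,i,j}$ has center $(0,\ldots,0)$ for $t=0,1$ and center $(1,\ldots,1)$ for $t=2,3$. The entries of $Z_{t+2}$ are units at each point of $B_{t,i,j}$.

The definitions give the following two facts. For fixed $t$, a polynomial $f=\sum\gamma_{b,c}Z_t^bZ_{t+1}^c$ is integral on all the $B_{t,i,j}$ if and only if
\begin{equation}\label{degree bound}
c\leq\lambda^N(b)\qquad\text{whenever }v(\gamma_{b,c})\leq-N.
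\end{equation}
Moreover, for $N\in\Z$ and $a,b,c\in\N^m$,
\begin{equation}\label{monomial integral}
p^{-N}Z_{t-1}^aZ_t^bZ_{t+1}^c\ \text{ is integral on all the }B_{t,i,j}\text{ if }a+c\leq\lambda^N(b).
\end{equation}

\subsection{Exponents of the elements of $R$}\label{subsec:exponents}

Let $f\in R$ and let $N\geq1$ be an integer. Let $\bar f$ be the image of $f$ when its coefficients are reduced modulo $p^{1-N}V$. Let $M_t\subset\N^{2m}$ be the set of pairs $(b,c)$ such that $Z_t^bZ_{t+1}^c$ occurs in the expansion of $\bar f$ in $Z_t,Z_{t+1}$.

By \eqref{degree bound}, the coefficient of $Z_t^b$ in $\bar f$ has multidegree at most $\lfloor\lambda^N(b)\rfloor$ in $Z_{t+1}$. For $D\in\N^m$, the products $Z_{t-1}^aZ_{t+1}^c$ with $a+c=D$ form a $\Z$-basis of the integral polynomials of multidegree at most $D$. Therefore we can write uniquely
\begin{equation}\label{bernstein}
\bar f=\sum_{a+c=\lfloor\lambda^N(b)\rfloor}\bar\gamma_{a,b,c}\,Z_{t-1}^aZ_t^bZ_{t+1}^c,\qquad\bar\gamma_{a,b,c}\in K/p^{1-N}V.
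\end{equation}
Let $S_t=S_t^N\subset\N^{3m}$ be the finite set of triples with $\bar\gamma_{a,b,c}\neq0$. Below, ``minimal'' refers to the componentwise order.

\begin{Prop}\label{propagation}
\begin{enumerate}
\item[\upshape(1)] Every minimal element of $S_t$ belongs to $NC$.
\item[\upshape(2)] If $x$ is a minimal element of $M_0$, then $x/N=(s_0,s_1)$ for a nonnegative orbit $(s_t)$. If $(s_t)_{t\geq0}$ is bounded, then this orbit is periodic.
\end{enumerate}
\end{Prop}
\begin{proof}
Write $\pr_{12}(a,b,c)=(a,b)$ and $\pr_{23}(a,b,c)=(b,c)$. The product $Z_{t-1}^aZ_{t+1}^c$ equals $Z_{t+1}^c$ plus monomials in $Z_{t+1}$ with larger exponents. So $M_t$ and $\pr_{23}S_t$ have the same minimal elements. By symmetry, these are also the minimal elements of $\pr_{12}S_{t+1}$. A triple of $S_t$ is determined by either of its two projections. Consequently:
\begin{itemize}
\item[$(\ast)$] a minimal element of $M_t$ is the image under $\pr_{23}$ of a minimal element of $S_t$, and the image under $\pr_{12}$ of a minimal element of $S_{t+1}$.
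\end{itemize}

Let $(a,b,c)$ be minimal in $S_t$ and put $x_0=(b,c)$. Choose a minimal element $x'=(b',c')$ of $M_t$ with $x'\leq x_0$, and put $(\delta,\delta')=x_0-x'$. We claim that $x'\preceq x_0$. By $(\ast)$, we have $(a',b',c')\in S_t$ with $a'=\lfloor\lambda^N(b')\rfloor-c'$. If $|\delta|>2|\delta'|$, then $|\delta|\geq1$, and \eqref{expansion} gives
$$a-a'=\lfloor\lambda^N(b)\rfloor-\lfloor\lambda^N(b')\rfloor-\delta'\geq(4|\delta|-1-|\delta'|)\one\geq0.$$
Then $(a',b',c')$ is strictly smaller than $(a,b,c)$, which is impossible. This proves the claim.

By $(\ast)$ again, $(b',c',c'')$ is minimal in $S_{t+1}$, where $c''=\lfloor\lambda^N(c')\rfloor-b'$. Put $x_1=(c',c'')$. By Lemma \ref{cone},
$$x_1\preceq H_N(x')\preceq H_N(x_0).$$
Repeating this step, we obtain $x_k\in\pr_{23}S_{t+k}$ with $x_{k+1}\preceq H_N(x_k)$ for all $k\geq0$. By Lemma \ref{cone} and induction, $y_k=H_N^k(x_0)-x_k$ lies in $\cK$. Since $x_k\geq0$, we get $x_0/N\in\Omega$.

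The same lemma shows that the norm of the second component of $y_k$ at least doubles at each step. If the sequence $H_N^k(x_0)$ is bounded, it follows that $y_k=0$ for all $k$. The sequence then lies in the finite set $\bigcup_t\pr_{23}S_t$. Since $H_N$ is bijective, $x_0$ is a periodic point.

Running the argument in the opposite direction gives $(b,a)/N\in\Omega$, which proves (1). For (2), apply the forward argument to the minimal triple of $S_0$ given by $(\ast)$, and the backward argument to the minimal triple of $S_1$.
\end{proof}

\subsection{A cycle of Weierstrass domains}\label{subsec:cycle}

For $z\in\KK^{2m}$, let $\mu_t(z)$ be the smallest valuation of an entry of $Z_t(z)$. Fix an integer $r$ with $r\geq1/d_{ij}$ for all $i,j$, and put
\begin{gather*}
W=\{z\mid\mu_0(z)+\mu_1(z)+\mu_2(z)+\mu_3(z)\geq2,\ \ \mu_0(z)\geq-r,\ \ \mu_1(z)\geq-r\},\\
W_t=\{z\in W\mid\mu_t(z)\geq1\}.
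\end{gather*}
These are Weierstrass domains. We have $W=W(G_0)$, where $G_0$ consists of the polynomials $p^rX_i$, $p^rY_i$ and $p^{-2}Z_{0,i}Z_{1,j}Z_{2,k}Z_{3,l}$.

On $B_{t,i,j}$ we have $\mu_t\geq4/d_{ij}$, $\mu_{t\pm1}\geq-1/d_{ij}$ and $\mu_{t+2}=0$. Since $d_{ij}\leq1$, it follows that $B_{t,i,j}\subseteq W_t$. In particular, $G_0\subset R$.

At each point $\min(\mu_t,\mu_{t+2})\leq0$, and so $W=W_0\cup W_1\cup W_2\cup W_3$. The entries of $Z_{t+2}$ are units on $W_t$, hence $W_t\cap W_{t+2}=\emptyset$. Finally, $D_t=W_t\cap W_{t+1}$ is the polydisc $\{\mu_t\geq1,\ \mu_{t+1}\geq1\}$. Thus the $W_t$ form a cycle of length four.

In the next lemma $t$ runs over $\Z$ and the data need not be periodic, so that we work on the universal cover of this cycle. We write $f\equiv g\pmod{p^k}$ if $(f-g)/p^k$ is integral on the domain in question.

\begin{Lem}\label{cousin}
Let $u_t\in\cO(D_t)$, $t\in\Z$, satisfy $u_t\equiv1\pmod p$. Then there are $U_t\in\cO(W_t)$ such that $U_t\equiv1\pmod p$ and $U_t=u_tU_{t+1}$ on $D_t$.
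\end{Lem}
\begin{proof}
We first solve the additive problem modulo $p$. Given integral $h_t\in\cO(D_t)$, we look for integral $g_t\in\cO(W_t)$ such that
\begin{equation}\label{additive}
g_t-g_{t+1}\equiv h_t\pmod p\qquad\text{on }D_t.
\end{equation}
Put $\eta_{t,i}=Z_{t,i}Z_{t+2,i}/p$. The products $\eta_{t,i}\eta_{t+1,j}$ are integral on $W$, and $\eta_{t,i}$ is integral on $W_t$. The products $\eta_{t,i}Z_{t\pm1,1}$ are also integral on $W_t$. Indeed, this is clear where $\mu_{t+1}\geq0$, and elsewhere $\mu_{t-1}=\mu_{t+1}<0$ and $\mu_t\geq2-2\mu_{t+1}$.

On $D_t$ we have $\eta_t\equiv Z_t/p$ and $\eta_{t+1}\equiv Z_{t+1}/p$ modulo $p$. By (W1), $h_t$ is congruent modulo $p$ to a polynomial in $\eta_t,\eta_{t+1}$ with coefficients in $V$. Write this polynomial as $h_t^++h_t^0+h_t^-$, collecting the monomials whose total degree in $\eta_t$ is respectively greater than, equal to, and smaller than their total degree in $\eta_{t+1}$. Then:
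\begin{itemize}
\item $h_t^0$ is integral on $W$;
\item $Z_{t-1,1}h_t^+$ is integral on $W_t$, and is congruent to $h_t^+$ on $D_t$ and to $0$ on $D_{t-1}$;
\item $Z_{t+2,1}h_t^-$ is integral on $W_{t+1}$, and is congruent to $h_t^-$ on $D_t$ and to $0$ on $D_{t+1}$.
\end{itemize}
Define $q_t\in\cO(W)$ by $q_0=0$ and $q_t-q_{t+1}=h_t^0$. The $q_t$ are integral, and
$$g_t=Z_{t-1,1}h_t^+-Z_{t+1,1}h_{t-1}^-+q_t$$
satisfies \eqref{additive}.

Now suppose that $u_t\equiv1\pmod{p^k}$ for all $t$, with $k\geq1$. Solve \eqref{additive} for $h_t=(u_t-1)/p^k$ and put $U_t^{(k)}=1+p^kg_t$. Then $u_tU_{t+1}^{(k)}/U_t^{(k)}\equiv1\pmod{p^{k+1}}$, and we repeat the process with these functions in place of the $u_t$. The products $U_t=\prod_{k\geq1}U_t^{(k)}$ converge and have the required properties.
\end{proof}

\subsection{Construction of elements of $R$}\label{subsec:construct}

We call $z\in\KK^{2m}$ \emph{generic} if none of its coordinates is $0$ or $1$. For generic $z$ we consider the linear form on $\R^{3m}$ given by
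$$\ell_{t,z}(a,b,c)=v(Z_{t-1}(z))\cdot a+v(Z_t(z))\cdot b+v(Z_{t+1}(z))\cdot c.$$

\begin{Prop}\label{separation}
Let $t\in\Z$, and let $(a,b,c)$ be a rational point of $C$ such that the forward orbits of $(b,a)$ and $(b,c)$ are unbounded. There is a finite set $G\subset R$ with the following property: if $z\in W_t$ is generic and all the elements of $G$ are integral at $z$, then $\ell_{t,z}(a,b,c)\geq1$.
\end{Prop}
\begin{proof}
Follow each of the two forward orbits until it reaches an escaping pair, and then continue as in Lemma \ref{escape}(2). This gives a chain of level $1$ whose entries are rational numbers with a common denominator $N\geq1$. Multiplying by $N$, we obtain a chain $(s_k)_{k\in\Z}$ of level $N$ in $\N^m$ such that $(s_{t-1},s_t,s_{t+1})=N(a,b,c)$. Moreover, $s_{k+1}=s_k+N\one$ for $k\gg0$ and $s_{k-1}=s_k+N\one$ for $k\ll0$.

On $D_k$, the entries of $Z_{k-1}$ and $Z_{k+2}$ are congruent to $1$ modulo $p$. Apply Lemma \ref{cousin} to $u_k=Z_{k+2}^{s_{k+2}}Z_{k-1}^{-s_{k-1}}$, and put
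$$F_k=p^{-N}Z_{k-1}^{s_{k-1}}Z_k^{s_k}Z_{k+1}^{s_{k+1}}\,U_k\in\cO(W_k).$$
Then $F_k=F_{k+1}$ on $D_k$. By \eqref{monomial integral}, $F_k$ is integral on every $B_{k,i,j}$. Each product $Z_{k-1,i}Z_{k,i}Z_{k+1,i}$ has valuation at least $2$ on $W_k$. Hence the supremum norm of $F_k$ tends to $0$ as $|k|\to\infty$. Let $n_0$ be the number of indices $k$ such that $F_k$ is not integral on $W_k$.

For $l\geq1$ and $j\in\Z/4\Z$, the $l$th elementary symmetric function of the family $(F_k)_{k\equiv j\bmod4}$ converges in $\cO(W_j)$. These four functions agree on the overlaps, so by (W2) they define $\theta_l\in\cO(W)$. The function $\theta_l$ is integral on $E(\lambda)$. By (W1), there is $g_l\in K[X,Y]$ such that $g_l-\theta_l$ is integral on $W$, and then $g_l\in R$. We take $G=\{g_l\mid1\leq l\leq n_0\}$.

Let $z\in W_t$ be generic with $\ell_{t,z}(a,b,c)<1$. Then $v(F_t(z))<0$. Let $l$ be the number of indices $k\equiv t\pmod4$ with $v(F_k(z))<0$, so that $1\leq l\leq n_0$. The product of these $l$ values has smaller valuation than every other term of $\theta_l(z)$. Hence $v(\theta_l(z))<0$, and $g_l$ is not integral at $z$.
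\end{proof}

\section{The dynamical criterion}\label{sec:criterion}

We now prove the two parts of Theorem \ref{thmB}, for an arbitrary excellent DVR $V$.

\subsection{Finite generation}

\begin{Thm}\label{fg}
If $\lambda$ has no bounded nonnegative orbit, then $R(\lambda)$ is a finitely generated $V$-algebra.
\end{Thm}
\begin{proof}
The tuples $(N,s_0,s_1,s_2,s_3)$ defining a $4$-periodic chain of level $N\in\R$ form a rational polyhedral cone. Choose finitely many integer vectors generating this cone, and let $G_1$ be the set of the corresponding polynomials $p^{-N}Z_0^{s_0}Z_1^{s_1}Z_2^{s_2}Z_3^{s_3}$. By \eqref{monomial integral}, $G_1\subset R$.

By Lemma \ref{polytope}, Proposition \ref{separation} applies to every vertex of the polytope $\{(a,b,c)\in C\mid|b|\leq m\kappa\}$ and to $t=0,\ldots,3$. Let $G_2\subset R$ be the union of the resulting finite sets, and put $G=G_0\cup G_1\cup G_2$.

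We show that $R=\Int_K(W(G),\O)$, which suffices by Lemma \ref{weierstrass fg}. Since $E(\lambda)\subseteq W(G)$, we only have to prove that every $f\in R$ is integral at every $z\in W(G)$. By continuity we may assume that $z$ is generic. Choose $t$ with $z\in W_t$ and put $\ell=\ell_{t,z}$. By the choice of $G_1$,
\begin{equation}\label{periodic bound}
\ell(a,b,c)\geq N\quad\text{if }\ldots,a,b,c,b,a,b,c,b,\ldots\text{ is a chain of level }N.
\end{equation}
Let $I$ be the set of indices $i$ with $v(Z_{t+1,i}(z))<0$. For $i\in I$, the coefficients of $a_i$ and $c_i$ in $\ell$ are equal and negative. All the other coefficients of $\ell$ are nonnegative. For $u\in\R^m$, let $u_I$ be obtained from $u$ by setting the entries outside $I$ equal to $0$.

\smallskip
\emph{Step 1.} Let $a,b,c\geq0$ satisfy $a+c\leq\lambda^N(b)$. Then $\ell(a,b,c)\geq N$ in each of the following cases: (i) $N\leq0$; (ii) $N=1$, $|b|\geq1$ and $I\neq\emptyset$.

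If $N\leq0$ and $I=\emptyset$, this is clear. Suppose that $I\neq\emptyset$, and put $a^*=\frac12\lambda^N(b)_I$. Then $\ell(a,b,c)\geq\ell(a^*,b,a^*)$. By \eqref{lower}, we have $0\leq2a^*\leq\lambda^N(b)$ and $|a^*|\geq\frac32|b|$, and then also $2b\leq\lambda^N(a^*)$. So \eqref{periodic bound} applies to $(a^*,b,a^*)$.

\smallskip
\emph{Step 2.} We have $\ell\geq1$ on $C$.

Let $(a,b,c)\in C$. If $|b|\leq m\kappa$, the claim holds by the choice of $G_2$. Suppose that $|b|>m\kappa$. By Step 1 we may assume that $I=\emptyset$. Since $(b,c)\in\Omega$, we have $b\leq\lambda(c)\leq\kappa|c|\one$, so $|c|\geq1$. In the same way $|a|\geq1$. By \eqref{lower}, any sequence of nonnegative vectors of norm $1$ is a chain of level $1$. Hence \eqref{periodic bound} gives
$$\ell(a,b,c)\geq\ell(a/|a|,b/|b|,c/|c|)\geq1.$$

\smallskip
\emph{Step 3.} Let $N\geq1$. If $a+c\leq\lambda^N(b)$ and $(a,b,c)\geq(a_0,b_0,c_0)$ for some $(a_0,b_0,c_0)\in NC$, then $\ell(a,b,c)\geq N$.

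If $I=\emptyset$, this follows at once from Step 2. Suppose that $I\neq\emptyset$. Put $\delta=b-b_0$ and $e=\lambda^N(b)-a_0-c_0$, so that $e\geq4|\delta|\one$ by \eqref{expansion}. Put $a_1=a_0+\frac12e_I$ and $c_1=c_0+\frac12e_I$. Since $(\delta,\frac12e_I)\in\cK$, the pairs $(b,a_1)$ and $(b,c_1)$ lie in $N\Omega$. Also $a_1+c_1\leq\lambda^N(b)$, with equality in the entries $i\in I$. Hence $(a_1,b,c_1)\in NC$, and Step 2 gives $\ell(a,b,c)\geq\ell(a_1,b,c_1)\geq N$.

\smallskip
\emph{Step 4.} Let $f\in R$. For each integer $N\geq1$, lift the nonzero coefficients in \eqref{bernstein} to $K$. This gives a polynomial $f_N$ with $f-f_N\in p^{1-N}V[X,Y]$, and $f_N=0$ for large $N$. Thus
$$f=h+\sum_{N\geq1}(f_N-f_{N+1}),\qquad h=f-f_1\in V[X,Y].$$

Rewrite $f_{N+1}$ in the basis used at level $N$, by multiplying its terms by powers of the expressions $Z_{t-1,i}+Z_{t+1,i}=1$. Since $f_N-f_{N+1}\in p^{-N}V[X,Y]$, this difference is a $V$-linear combination of monomials $p^{-N}Z_{t-1}^aZ_t^bZ_{t+1}^c$ with $a+c=\lfloor\lambda^N(b)\rfloor$. Each triple which occurs is at least as large as an element of $S_t^N\cup S_t^{N+1}$. By Proposition \ref{propagation}(1) and Lemma \ref{chains}, it is at least as large as a point of $NC$. So $f_N-f_{N+1}$ is integral at $z$, by Step 3.

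By \eqref{monomial integral}, $f_N-f_{N+1}$ is also integral on all the $B_{t,i,j}$. Hence so is $h$, and $h$ satisfies \eqref{degree bound}. Since its coefficients lie in $V$, it is a $V$-linear combination of monomials $p^{-N}Z_t^bZ_{t+1}^c$ with $N\leq0$ and $c\leq\lambda^N(b)$. These are integral at $z$ by Step 1. Therefore $f$ is integral at $z$.
\end{proof}

\subsection{Failure of Noetherianity}

\begin{Thm}\label{nonnoeth}
If $\lambda$ has a bounded nonnegative orbit, but no periodic nonnegative orbit, then $R(\lambda)$ is not Noetherian.
\end{Thm}
\begin{proof}
Let $(s_t^*)$ be a bounded nonnegative orbit and put $x^*=(s_0^*,s_1^*)$. Take $\xi$ as in Lemma \ref{support}, and let $w=v_{0,\xi}$ be the corresponding monomial valuation of $K(X,Y)$.

Let $f\in R$. Consider a term $\gamma X^bY^c$ of $f$ with $v(\gamma)=-N\leq-1$. Then $(b,c)\geq x$ for some minimal element $x$ of the set $M_0$ attached to $f$ and $N$. By Proposition \ref{propagation}(2), $x/N$ lies on a nonnegative orbit. This orbit is not periodic, so its forward part is unbounded. By Lemma \ref{support}, $\xi\cdot(b,c)\geq\xi\cdot x>N$, that is, $w(\gamma X^bY^c)>0$. In particular, the constant term of $f$ lies in $V$. Since $\xi$ has positive entries, $w$ is positive on all the other terms of $f$. Hence
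$$\mathfrak q=\{f\in R\mid w(f)>0\}$$
is an ideal of $R$, and $R=V+\mathfrak q$.

Suppose that $\mathfrak q=(f_1,\ldots,f_k)$. Choose $\xi'\in\Q_{>0}^{2m}$ close to $\xi$, such that $\xi'\cdot x^*<1$ and such that $w'=v_{0,\xi'}$ is positive on $f_1,\ldots,f_k$. We claim that $w'\geq0$ on $R$. Let $f\in R$. For each $n$ we can write $f=P_n+Q_n$, with $P_n\in V[f_1,\ldots,f_k]$ and $Q_n\in\mathfrak q^n$. Then $w'(P_n)\geq0$ and $w(Q_n)\to\infty$. So each coefficient of $f$ is the limit of the corresponding coefficients of the $P_n$, and therefore $w'(f)\geq0$.

Choose $z\in\KK^{2m}$ with $v(z)=\xi'$. This point is generic, and every element of $R$ is integral at $z$. In particular $z\in W$. Since $\mu_2(z)=\mu_3(z)=0$, we have $z\in W_t$ with $t=0$ or $t=1$.

Finally, choose a rational point $x=x^*+(\delta,\delta')$ with $\xi'\cdot x<1$, where $(\delta,\delta')$ and $(\delta',\delta)$ are nonzero elements of $\cK$. This is possible because the set of such pairs is a cone with nonempty interior. By Lemma \ref{cone}, the orbit $(s_k)$ with $(s_0,s_1)=x$ is nonnegative and unbounded in both directions. Proposition \ref{separation} now gives
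$$1\leq\ell_{t,z}(s_{t-1},s_t,s_{t+1})=\xi'\cdot x<1.$$
This contradiction shows that $\mathfrak q$ is not finitely generated.
\end{proof}

\section{Turing machines and undecidability}\label{sec:machines}

In this section we attach to a Turing machine an expanding system of size $13$, to which one of Theorems \ref{fg} and \ref{nonnoeth} always applies. We then draw the consequences.

A Turing machine has states $1,\ldots,Q$, symbols $1,\ldots,A$, and a partially defined transition function. This function sends a state and a scanned symbol to a new state, a new symbol, and a move to the left or to the right. The machine halts when the function is undefined. It is mortal if it halts from every configuration, where the two-sided infinite tape may carry an arbitrary sequence of symbols.

\begin{Thm}[Hooper \cite{Hooper}; see also \cite{KO}]\label{hooper}
There is no algorithm which decides whether a given Turing machine is mortal.
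\end{Thm}

\subsection{From machines to recurrences}

Piecewise affine maps below have finitely many pieces and are defined over $\Q$. The first lemma is Moore's encoding \cite{Moore}, with an extra coordinate to make the map injective.

\begin{Lem}\label{moore}
From a Turing machine $M$ one can compute a finite disjoint union $P$ of compact rational boxes in $\R^3\setminus\{0\}$, and an injective map $T\colon P\to\R^3\setminus\{0\}$ which is affine on each box, with the following property: $M$ is not mortal if and only if there is a sequence $(a_t)_{t\in\Z}$ in $P$ with $a_{t+1}=T(a_t)$ for all $t$.
\end{Lem}
\begin{proof}
Put $\varphi_\sigma(x)=(2\sigma-1+x)/(2A+1)$ for each symbol $\sigma$. The intervals $\varphi_\sigma([0,1])$ are disjoint subsets of $[0,1]$. Attach to $x\in[0,1]$ a finite or infinite word as follows. If $x=\varphi_\sigma(x')$ with $x'\in[0,1]$, it is $\sigma$ followed by the word of $x'$; otherwise it is empty. Every infinite word arises in this way.

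For each pair $(q,\sigma)$ on which the transition function is defined, and each symbol $\varsigma$, consider the box of points
$$(2q+\varphi_\varsigma(x),\ \varphi_\sigma(y),\ h),\qquad x,y,h\in[0,1].$$
Let $P$ be the union of these boxes. Number them, and choose injective affine maps $\psi_k\colon[0,1]\to[0,1]$ with disjoint images, one for each box. Suppose that the $k$th box corresponds to a transition with new state $q'$ and new symbol $\sigma'$. We let $T$ send the point above to
$$(2q'+\varphi_{\sigma'}\varphi_\varsigma(x),\ y,\ \psi_k(h))\qquad\text{or}\qquad(2q'+x,\ \varphi_\varsigma\varphi_{\sigma'}(y),\ \psi_k(h)),$$
according as the move is to the right or to the left. This map is injective.

A point $(2q+x,y,h)$ describes a partially specified configuration. Its state is $q$, the word of $x$ is written to the left of the head, and the word of $y$ is written from the scanned cell to the right. On $P$, the map $T$ performs one step of $M$ and only consults specified cells. Hence, if all the forward iterates of a point lie in $P$, then $M$ runs forever from any completion of its configuration. Conversely, a configuration from which $M$ never halts gives such a point. By compactness, a one-sided infinite sequence of iterates in $P$ exists if and only if a two-sided one does.
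\end{proof}

\begin{Lem}\label{second order}
From $M$ one can compute a continuous piecewise affine map $\Phi\colon\R^{12}\to\R^{12}$ and an integer $B$ such that the recurrence
\begin{equation}\label{recurrence}
x_{t-1}+x_{t+1}=\Phi(x_t)\qquad(t\in\Z)
\end{equation}
has the following properties.
\begin{enumerate}
\item[\upshape(1)] It has no periodic solution.
\item[\upshape(2)] If $M$ is mortal, it has no bounded solution.
\item[\upshape(3)] If $M$ is not mortal, it has a solution with all entries in $[-B,B]$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\iota_j\colon\R^3\to\R^9=(\R^3)^3$, $j\in\Z/3\Z$, be the three block inclusions. Put $P'=\bigcup_j\iota_j(P\cap T(P))$, and define $\Psi$ on $P'$ by
$$\Psi(\iota_j(a))=\iota_{j+1}(Ta)+\iota_{j-1}(T^{-1}a).$$
This map is affine on each of finitely many disjoint polytopes. Extend it to a continuous piecewise affine map of $\R^9$, for instance by applying the formula $u\mapsto\min_{y\in P'}(\Psi_i(y)+L\|u-y\|_\infty)$ to each component, with $L$ a Lipschitz constant. For $(u,e)\in\R^9\times\R^2$, let $\Delta(u,e)$ be the $\|\cdot\|_\infty$-distance from $(u,e)$ to the set
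$$P'\times\{e\mid\tfrac12\leq\|e\|_\infty\leq1\}.$$
If $P'$ is empty, take $\Psi=0$ and $\Delta=1$. We define, for $w\in\R$,
$$\Phi(u,e,w)=\big(\Psi(u),\ \tfrac65e,\ 2w+\Delta(u,e)\big).$$

Let $(u_t,e_t,w_t)$ be a bounded solution. The sequence $(w_t)_{t\in\Z}$ is convex and bounded, so it is constant. Hence $\Delta(u_t,e_t)=0$, and so $u_t\in P'$ and $e_t\neq0$ for all $t$. The characteristic roots $(3\pm4\sqrt{-1})/5$ of the recurrence for $e_t$ are not roots of unity. So $(e_t)$ is not periodic, which proves (1).

Each point of $P'$ has exactly one nonzero block. Therefore, if $u_t=\iota_j(a)$, then
$$\{u_{t-1},u_{t+1}\}=\{\iota_{j-1}(T^{-1}a),\ \iota_{j+1}(Ta)\}.$$
After reversing time if necessary, induction in both directions gives $u_t=\iota_{j+t}(a_t)$ for a fixed $j$, with $a_{t+1}=T(a_t)$. By Lemma \ref{moore}, $M$ is not mortal. This proves (2).

For (3), take $(a_t)$ as in Lemma \ref{moore}. Put $u_t=\iota_t(a_t)$, $w_t=0$ and $e_t=(\cos t\vartheta,\sin t\vartheta)$, where $\cos\vartheta=3/5$. This is a solution, and we may take $B=2Q+1$.
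\end{proof}

\subsection{From recurrences to expanding systems}

An arbitrary recurrence becomes concave and increasing once we add one rapidly expanding coordinate.

\begin{Lem}\label{concave}
Given a continuous piecewise affine map $\Phi\colon\R^{m-1}\to\R^{m-1}$ and an integer $B$, one can compute an expanding system $\lambda$ of size $m$ such that:
\begin{enumerate}
\item[\upshape(1)] if $\lambda$ has a bounded (resp., periodic) orbit, then \eqref{recurrence} has a bounded (resp., periodic) solution;
\item[\upshape(2)] if \eqref{recurrence} has a solution with entries in $[-B,B]$, then $\lambda$ has a bounded nonnegative orbit.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $\Phi_m=0$. Choose rational affine forms $l_k$ such that $\Phi$ is affine on each chamber of the arrangement of hyperplanes $l_k=0$. Across a wall contained in $l_k=0$, the formula for $\Phi_i$ changes by a multiple of $l_k$. So, for a large integer $L_0$, the function $\Gamma=-L_0\sum_k|l_k|$ makes all the functions $\Phi_i+\Gamma$ concave.

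For $b\in\R^m$, put $x(b)=(b_1-b_m,\ldots,b_{m-1}-b_m)$ and
$$\lambda_i(b)=(\Phi_i+\Gamma)(x(b))+L\sum_{j=1}^mb_j-D.$$
This function is the minimum of its affine pieces. Choose the integer $L\geq4$ so that all their linear coefficients are at least $4$. Let $B'$ be an integer bounding the absolute value of $g(x)=\Gamma(x)+L\sum_jx_j$ on $[-B,B]^{m-1}$. Choose the integer $D\geq B'+(Lm-2)B$ so that all the constant terms of the affine pieces are negative.

We have $x(\lambda(b))=\Phi(x(b))$. So $x$ maps orbits of $\lambda$ to solutions of \eqref{recurrence}, which proves (1). Conversely, let $(x_t)$ be a solution with entries in $[-B,B]$. The sequence $s_t=(x_t,0)+y_t\one$ is an orbit of $\lambda$ if and only if
$$y_{t-1}+y_{t+1}=Lm\,y_t+g(x_t)-D\qquad\text{for all }t.$$
Since $Lm>2$, the contraction principle gives a bounded solution with
$$\Big|y_t-\frac{D}{Lm-2}\Big|\leq\frac{B'}{Lm-2}.$$
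Then $y_t\geq B$, so $s_t\geq0$. This proves (2).

It remains to replace $\lambda(b)$ with $\varepsilon\lambda(b/\varepsilon)$ for a small rational $\varepsilon>0$. This multiplies the orbits and the constant terms by $\varepsilon$, and so achieves $d_{ij}\leq1$.
\end{proof}

\begin{Ex}\label{ex8}
Omit the coordinates $u$ in the proof of Lemma \ref{second order}. The resulting recurrence in $\R^3$ has a bounded solution and no periodic one. Lemma \ref{concave} and Theorem \ref{nonnoeth} then give, for every $V$, a finite union of polydiscs in $\KK^8$ whose ring of integer-valued polynomials is not Noetherian.
\end{Ex}

\subsection{The main theorem}

\begin{Thm}\label{main}
From a Turing machine $M$ one can compute an expanding system $\lambda_M$ of size $13$ such that, for every excellent DVR $V$, the Krull domain $R(\lambda_M)$ is a finitely generated $V$-algebra if $M$ is mortal, and is not Noetherian otherwise. In particular, Theorem \ref{thmA} holds.
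\end{Thm}
\begin{proof}
Apply Lemma \ref{concave} to the data given by Lemma \ref{second order}. If $M$ is mortal, then $\lambda_M$ has no bounded orbit, and Theorem \ref{fg} applies. Otherwise, $\lambda_M$ has a bounded nonnegative orbit and no periodic orbit, and Theorem \ref{nonnoeth} applies.

Now let $V=\Z_{(p)}$, and let $r$ be as in \S\ref{subsec:cycle}. The set $p^rE(\lambda_M)\subseteq\O_p^{26}$ is a finite union of polydiscs with nonnegative rational radii and with centers $(0,\ldots,0)$ and $(p^r,\ldots,p^r)$. Its ring of integer-valued polynomials is isomorphic to $R(\lambda_M)$. For $n>26$, taking the product with $\O_p^{n-26}$ replaces this ring with a polynomial ring over it. Theorem \ref{thmA} now follows from Theorem \ref{hooper}.
\end{proof}

Next we pass to algebras over $\Z$ and over a field.

\begin{Cor}\label{global}
Let $D=\Z$ and let $p$ be a prime, or let $D=k[\tau]$ for a field $k$ and $p=\tau$. Put $V=D_{(p)}$ and
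$$R_M=D[1/p][X,Y]\cap R(\lambda_M).$$
Then $R_M$ is a finitely generated $D$-algebra if $M$ is mortal, and is not Noetherian otherwise. In particular, Theorem \ref{thmC}\textup{(a)} holds.
\end{Cor}
\begin{proof}
The ring $R(\lambda_M)$ is the localization of $R_M$ at $D\setminus pD$. This settles the case in which $M$ is not mortal. If $M$ is mortal, choose finitely many generators of the $V$-algebra $R(\lambda_M)$ which lie in $R_M$ and include the $p^rX_i$ and $p^rY_i$. The $D$-algebra which they generate agrees with $R_M$ after localizing at $D\setminus pD$, and also after inverting $p$. So it equals $R_M$.

Let $D=k[\tau]$, and let $A$ be the ring of elements of $k[\tau^{\pm1}][X,Y]$ which are integral on all the polydiscs $B_{0,i,j}$ and $B_{1,i,j}$. These polydiscs are centered at the origin. So $A$ is a normal algebra generated by finitely many monomials in $\tau^{\pm1},X,Y$, which can be computed and do not depend on $k$. The automorphism $\sigma$ sends $Z_t$ to $Z_{t+2}$. Hence $R_M=A\cap\sigma(A)$.
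\end{proof}

The last result uses a gluing of Danielewski type; see \cite{Winkelmann} for the general relation between such intersections and additive group actions.

\begin{Cor}\label{Ga}
For $D=k[\tau]$, the ring $R_M$ is the ring of invariants of a $\Ga$-action on a normal affine $k$-variety of dimension $28$. The variety and the action are defined over the prime field and can be computed from $M$. In particular, Theorem \ref{thmC}\textup{(b)} holds.
\end{Cor}
\begin{proof}
Let $S=k[\tau^{\pm1}][X,Y]$, let $A$ be as in the previous proof, and let $y$ be a new variable. Consider the subrings of $S[y]$ given by
$$Q_1=A[y/\tau],\qquad Q_2=\sigma(A)[(y+1)/\tau],\qquad Q=Q_1\cap Q_2.$$
They are normal, they contain $y$, and each becomes $S[y]$ after inverting $\tau$.

Let $b_i$ and $b_j'$ be the evident finite sets of generators of $Q_1$ and $Q_2$. Find $N$ such that $\tau^Nb_i\in Q_2$ and $\tau^Nb_j'\in Q_1$ for all $i,j$. Then the algebra
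$$Q'=k\big[\,y,\ (y+1)^Nb_i,\ y^Nb_j'\,\big]$$
is contained in $Q$. Both $Q'[1/(y+1)]$ and $Q'[1/y]$ contain $Q$. Since $y$ and $y+1$ generate the unit ideal of $Q'$, we get $Q=Q'$. Thus $Q$ is a normal affine domain of dimension $28$ with explicit generators, and a presentation is obtained by elimination over the prime field.

Let $\Ga$ act on $S[y]$ by fixing $S$ and sending $y$ to $y+\tau u$, for $u\in\Ga$. This action preserves $Q_1$ and $Q_2$. Its ring of invariants on $Q$ is $Q\cap S=A\cap\sigma(A)=R_M$.
\end{proof}

\begin{Rem}
We do not know whether Noetherianity is decidable for finite unions of polydiscs when $2\leq n\leq25$. Also, Theorem \ref{thmB} makes no assertion about systems with a periodic nonnegative orbit; the coordinates $e$ in Lemma \ref{second order} serve only to exclude this case.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{AP} D. Ait Elhadi and G. Peruginelli, \emph{Class groups of polynomial Krull domains}, arXiv:2610.38457.

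\bibitem{BBKPT} V. D. Blondel, O. Bournez, P. Koiran, C. H. Papadimitriou and J. N. Tsitsiklis, \emph{Deciding stability and mortality of piecewise affine dynamical systems}, Theoret. Comput. Sci. \textbf{255} (2001), 687--696.

\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean Analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem{Chang} G. W. Chang, \emph{The ideal class group of polynomial overrings of the ring of integers}, J. Korean Math. Soc. \textbf{59} (2022), 571--594.

\bibitem{CP} G. W. Chang and G. Peruginelli, \emph{Geometric configuration of integrally closed Noetherian domains}, arXiv:2601.22314.

\bibitem{DK} H. Derksen and G. Kemper, \emph{Computing invariants of algebraic groups in arbitrary characteristic}, Adv. Math. \textbf{217} (2008), 2089--2129; arXiv:0704.2594.

\bibitem{vdE} A. van den Essen, \emph{An algorithm to compute the invariant ring of a $G_a$-action on an affine variety}, J. Symbolic Comput. \textbf{16} (1993), 551--555.

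\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 65--168.

\bibitem{Heinzer} W. Heinzer, \emph{On Krull overrings of a Noetherian domain}, Proc. Amer. Math. Soc. \textbf{22} (1969), 217--222.

\bibitem{Hirzebruch} F. Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. (2) \textbf{19} (1973), 183--281.

\bibitem{Hooper} P. K. Hooper, \emph{The undecidability of the Turing machine immortality problem}, J. Symbolic Logic \textbf{31} (1966), 219--234.

\bibitem{KO} J. Kari and N. Ollinger, \emph{Periodicity and immortality in reversible computing}, in: MFCS 2008, Lecture Notes in Comput. Sci. 5162, Springer, 2008, 419--430.

\bibitem{Keel} S. Keel, \emph{Polarized pushouts over finite fields}, Comm. Algebra \textbf{31} (2003), 3955--3982; arXiv:math/0204243.

\bibitem{Mondal} P. Mondal, \emph{When is the intersection of two finitely generated subalgebras of a polynomial ring also finitely generated?}, Arnold Math. J. \textbf{3} (2017), 333--350; arXiv:1301.2730.

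\bibitem{Moore} C. Moore, \emph{Unpredictability and undecidability in dynamical systems}, Phys. Rev. Lett. \textbf{64} (1990), 2354--2357.

\bibitem{Mumford} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem{Nagata} M. Nagata, \emph{On the 14-th problem of Hilbert}, Amer. J. Math. \textbf{81} (1959), 766--772.

\bibitem{Per} G. Peruginelli, \emph{Polynomial Dedekind domains with finite residue fields of prime characteristic}, Pacific J. Math. \textbf{324} (2023), 333--351.

\bibitem{Rees} D. Rees, \emph{On a problem of Zariski}, Illinois J. Math. \textbf{2} (1958), 145--149.

\bibitem{Totaro} B. Totaro, \emph{Hilbert's 14th problem over finite fields and a conjecture on the cone of curves}, Compos. Math. \textbf{144} (2008), 1176--1198.

\bibitem{Winkelmann} J. Winkelmann, \emph{Invariant rings and quasiaffine quotients}, Math. Z. \textbf{244} (2003), 163--174.

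\end{thebibliography}

\end{document}
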